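\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,amsmath,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\calO}{\mathcal O}
\newcommand{\calT}{\mathcal T}
\newcommand{\calF}{\mathcal F}
\newcommand{\calX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fD}{\mathfrak D}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\title{Shapes of periodic tori and unit lattices ordered by volume and by systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

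\begin{document}

\begin{abstract}
The periods of a compact diagonal orbit on $\PGL(n,\R)/\PGL(n,\Z)$ form a lattice, and the shapes of these lattices are known to be dense. Gromov and Margulis asked how they are distributed. For the ordering by volume, Margulis expected the mass to escape to infinity.

We show that this expectation is false for every odd prime $n$ and true for $n=4$. For all large $n$, we prove that every limit distribution is singular to Haar measure. We also prove that the shapes of the unit lattices of number fields ordered by systole do escape to infinity, in every signature of unit rank at least two.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the shape of a typical periodic torus, and of a typical unit lattice.

Let $n\geq3$ and $r=n-1$. A \emph{periodic torus} is a compact orbit of the diagonal subgroup of $\PGL(n,\R)$ on $\PGL(n,\R)/\PGL(n,\Z)$. Its periods form a lattice in $\fa=\{x\in\R^n:\sum x_i=0\}$, whose covolume is the \emph{volume} of the torus. Rescaling this lattice gives its \emph{shape}, a point of the space $\calX\simeq\SL(r,\R)/\SL(r,\Z)$ of lattices of covolume one in $\fa$. A number field of unit rank $r$ has a shape in the same way, and its regulator plays the role of the volume.

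\textbf{What is known about shapes?}
For $n=3$, Cusick \cite{Cus} and David--Shapira \cite{DS} found curves of limit shapes, and Corso--Rodriguez Hertz \cite{CRH} showed that the shapes are unbounded. Dang--Gargava--Li proved that they are dense, first for $n=3$ \cite{DGL1} and then for all $n$ \cite{DGL2}. For work on fields with special Galois groups, see \cite{Cetal} and its references.

The density theorems rest on thin families and do not say how often a shape occurs. That question is due to Gromov and Margulis. It was recorded by Reznikov \cite{Rez}, and we follow the account in \cite{CRH}. One orders tori or fields by discriminant (the arithmetic ordering), by volume (geometric) or by systole (dynamical), and asks for the limit distribution of the shapes. Comparing the last two orderings is the main motivation given in \cite{DGL1}.

Let $\calT(V)$ be the set of periodic tori of volume at most $V$, which is finite \cite{Oh}. Let $\mu_V$ be the distribution of the shape of a uniformly random element of $\calT(V)$. Corso and Rodriguez Hertz ask for the limit points of $\mu_V$, and they report that Margulis expects most of the mass to escape.

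\textbf{Main results:}
Call a lattice in $\fa$ with basis $b_1,\dots,b_r$ \emph{resonant} if the $r^2$ coordinates $(b_k)_i$, $1\le i,k\le r$, are linearly dependent over $\Q$. This does not depend on the basis. The resonant lattices form a countable union of hypersurfaces in $\calX$, so they have Haar measure zero.

\begin{theorem}\label{th:volume}
As $V\to\infty$, the following hold.
\begin{enumerate}
\item If $n$ is an odd prime, no mass escapes. There is a compact set $\Omega\subset\calX$ with $\mu_V(\calX\setminus\Omega)\ll\exp(-V^{1/r})$.
\item If $n=4$, all the mass escapes: $\mu_V(\Omega)\to0$ for every compact $\Omega\subset\calX$.
\item There is $n_0$ such that, for every $n\geq n_0$, there is a closed set $\mathcal Z\subset\calX$ of resonant lattices with
\[ \mu_V(\Omega)\ll_\Omega\exp\big(-\tfrac n4V^{1/r}\big)\qquad\text{for every compact }\Omega\subset\calX\setminus\mathcal Z. \]
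\end{enumerate}
\end{theorem}

Thus, for a large prime $n$, every limit of $\mu_V$ is a probability measure supported on a compact set of Haar measure zero, even though the shapes are dense.

Part (1) has a counterpart for fields. A number field is \emph{primitive} if its only subfields are $\Q$ and itself.

\begin{theorem}\label{th:regulator}
Fix a signature of unit rank $r\geq2$. There are $c>0$ and a compact set $\Omega\subset\calX$ such that, among the primitive fields of this signature with regulator at most $V$, the proportion with shape outside $\Omega$ is $O(\exp(-cV^{1/r}))$.
\end{theorem}

The systole ordering behaves in the opposite way. Fix a signature of degree $n$ and unit rank $r\geq2$, and a norm $\|\cdot\|$ on $\R^n$ invariant under permutations. Write $\psi$ for the logarithmic embedding, and $\lambda_1(K)\le\lambda_2(K)$ for the first two successive minima of $\psi(\calO_K^\times)$. Let $\calF(T)$ be the set of isomorphism classes of fields of this signature that are generated by a unit $\alpha$ with $\|\psi(\alpha)\|\le T$. Asking that $\alpha$ generate the field makes this set finite. For a primitive field the condition just means $\lambda_1(K)\le T$.

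\begin{theorem}\label{th:systole}
For $0<\varepsilon<1/2$ there is $c>0$ such that, for large $T$ and $1\le C\le T^{1/2-\varepsilon}$,
\[ \#\{K\in\calF(T):\lambda_2(K)\le CT\}\le\exp(-cT/C^2)\cdot\#\calF(T). \]
In particular $\lambda_2(K)>T^{3/2-\varepsilon}$ for almost all $K\in\calF(T)$, and the proportion of $K\in\calF(T)$ with shape in a given compact set tends to $0$.
\end{theorem}

\begin{rem}
\begin{enumerate}
\item The tori in \cite{CRH} are orbits of the positive diagonal group on $\SL(n,\R)/\SL(n,\Z)$. This changes multiplicities and period lattices by bounded factors, and the proofs of Theorem \ref{th:volume}(1),(2) still apply. In (3), shapes are not taken modulo rotations, as in \cite{DGL1}.
\item Theorem \ref{th:systole} concerns the units of the maximal order, not only those of $\Z[\alpha]$.
\end{enumerate}
\end{rem}

\textbf{Sketch of the proofs:}
An order whose regulator is small compared with its discriminant has many ideal classes, and so gives many tori. Explicit families, such as those of Ankeny--Brauer--Chowla \cite{ABC}, provide these orders. Theorem \ref{th:volume}(1),(2) and Theorem \ref{th:regulator} follow by comparing such families with the number of short units.

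For Theorem \ref{th:volume}(3), view the conjugates of a basis of units as $n$ points of $\mathbb G_m^r$. Ramified primes and non-maximal orders force these points to collide $p$-adically. We measure all the collisions at once with a polynomial that vanishes to high order along the diagonals of $(\mathbb G_m^r)^n$. Near a non-resonant shape one monomial dominates the others, so its value is not zero. This gives $\log D_K\le9R^{1/r}$ for a torus of volume $R$, an inequality of Remak's type \cite{Rem} whose constant does not depend on $n$. A second inequality bounds the number of tori with given periods.

For Theorem \ref{th:systole}, we move the minimal polynomial $f$ of $\alpha$ along a short piece of the pencil $f+tx^{n-1}$. We build one auxiliary polynomial for the whole piece. Its value at a unit of prescribed size is small, but is divisible by a high power of every ramified prime, so it vanishes. Hence, if many fibres have a second small unit, that unit is an algebraic function of $t$. It must then be a unit of $\Q[x,x^{-1}]$, which is impossible. No information on the index $[\calO_K:\Z[\alpha]]$ is needed.

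\subsection{Some side remarks}
\begin{enumerate}
\item Auxiliary polynomials on short intervals go back to Bombieri--Pila \cite{BP} and to Heath-Brown's approximate determinant method \cite{HB}. Reuss \cite{Reu} and recently Diao \cite{Dia} applied that method to small solutions of Pell's equation, the rank one relative of Proposition \ref{pr:pencil}. Turning a congruence modulo a large ideal into an algebraic relation is in the spirit of Bugeaud--Corvaja--Zannier \cite{BCZ}.
\item We prove nothing about the arithmetic ordering, where equidistribution is conjectured. For $n\ne4$ we do not identify the limit of $\mu_V$ or show that it exists. For composite $n>4$ we do not decide whether mass escapes.
\end{enumerate}

\section{Background}

\subsection{Number theoretic preliminaries}
Let $K$ have degree $n$, signature $(r_1,r_2)$ and discriminant $D_K$. Number its embeddings $\sigma_1,\dots,\sigma_n$ with the real ones first and conjugate ones adjacent, and put $\psi(u)=(\log|\sigma_iu|)_i$. Let $\fa$ be the space of $x\in\R^n$ with sum zero and with equal coordinates at conjugate embeddings. It has dimension $r=r_1+r_2-1$. We normalise its measure so that $\psi(\calO^\times)$ has covolume equal to the regulator $R(\calO)$. In the totally real case the measure is $dx_1\cdots dx_r$.

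Implied constants may depend on $n$ and on the norm. The height of an integer polynomial is the largest absolute value of a coefficient. We use the following facts.
\begin{enumerate}
\item[(F1)] By Northcott's theorem, $\lambda_1(K)\gg1$. So $R(\calO_K)\gg1$, and for $T\geq1$ there are $O(T^r)$ units in $K$ with $\|\psi(u)\|\le T$.
\item[(F2)] We have $v_p(D_K)\le n-1$ for $p>n$, and $v_p(D_K)=O(1)$ for $p\le n$.
\item[(F3)] There are $O(X^{c_0(\log n)^2})$ fields of degree $n$ with $|D_K|\le X$, where $c_0$ is absolute (\cite{LOT}, and \cite{Sch} for small $n$).
\item[(F4)] The number $h(\calO)$ of invertible ideal classes of a totally real order satisfies $h(\calO)R(\calO)\gg_\varepsilon\disc(\calO)^{1/2-\varepsilon}$. Also $h(\calO_K)\ll_\varepsilon D_K^{1/2+\varepsilon}$.
\end{enumerate}
For maximal orders, (F4) follows from the Brauer--Siegel theorem. Passing to an order of index $m$ and conductor $\mathfrak f$ multiplies $hR$ by $\#(\calO_K/\mathfrak f)^\times/\#(\calO/\mathfrak f)^\times\geq m\prod_{p\mid m}(1-1/p)^n$; see \cite[\S I.12]{Neu}.

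\subsection{Periodic tori and their units}
Periodic tori correspond bijectively to isomorphism classes of triples $(K,\sigma,[M])$. Here $K$ is totally real of degree $n$, $\sigma$ is a numbering of its embeddings, and $[M]$ is a full lattice in $K$ modulo $K^\times$ (see \cite{ELMV}). The period lattice is $\psi(U)$, where $U=\{u\in K:uM=M\}$. We call $U$ the \emph{unit group} of the torus. An order $\calO$ thus gives at least $h(\calO)$ tori of volume $R(\calO)$.

\begin{lem}\label{le:few}
For $T\geq1$, at most $e^{O(T)}$ fields of degree $n$ are generated by a unit $\alpha$ with $\|\psi(\alpha)\|\le T$. At most $e^{O(T)}$ periodic tori have such a generator in their unit group.
\end{lem}
\begin{proof}
The minimal polynomial of $\alpha$ has height $e^{O(T)}$, which gives the first claim. Its discriminant $\Delta$ is also $e^{O(T)}$. Suppose $\alpha M=M$. By Minkowski's theorem, some $x\in M\setminus\{0\}$ has $|\Nm x|$ at most the covolume of $\sigma(M)$. Then $x^{-1}M$ contains $\Z[\alpha]$ with index at most $\sqrt\Delta$. This leaves $\Delta^{O(1)}$ possibilities for $[M]$.
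\end{proof}

\section{Tori and fields of small volume}
In this section and the next, $L=V^{1/r}$.

\begin{lem}\label{le:many}
For every $n\geq3$ we have $\#\calT(V)\geq\exp((n-1-o(1))L)$ as $V\to\infty$.
\end{lem}
\begin{proof}
Let $t$ be a large integer and $f=(x-t)\prod_{i=1}^r(x-i)-1$. Sign changes show that $f$ has real roots $\theta_i$ with $|\theta_i-i|\asymp1/t$ for $i\le r$, and $\theta_n=t+O(1)$. A non-constant monic integer factor $g$ with $g(\theta_n)\neq0$ would satisfy $0<|g(i)|\ll1/t$ for some $i$. So $f$ is irreducible.

The order $\calO=\Z[\theta]$, where $f(\theta)=0$, has discriminant $\asymp t^{2r}$. The elements $\theta-i$ are units, with $\psi(\theta-i)=(\log t)(e_n-e_i)+O(1)$. Hence $R(\calO)\le(\log t+O(1))^r$. Choose $t$ with $\log t=L-O(1)$ and $R(\calO)\le V$, and apply (F4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:volume}(1)]
As $n$ is prime, every unit other than $\pm1$ generates the field. By Lemma \ref{le:few} there is $\eta>0$ such that, for large $V$, at most $e^{L/2}$ tori have a non-zero period of norm at most $\eta L$. By Lemma \ref{le:many}, $\#\calT(V)\geq e^{3L/2}$. Every other torus in $\calT(V)$ has a shape whose first minimum exceeds $\eta$. We conclude by Mahler's criterion.
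\end{proof}

\begin{proof}[Proof of Theorem \ref{th:volume}(2)]
Let $x,y>1$ be integers with $x^2-2y^2=-1$, and put $d=y^2-1$. Then $2d=x^2-1$, so neither $d$ nor $2d$ is a square. The quartic order $\calO=\Z[\sqrt2,\sqrt d]$ has discriminant $\asymp y^4$. Its units
\[ 1+\sqrt2,\qquad y+\sqrt d,\qquad x+\sqrt{2d} \]
lie in three different quadratic subfields, so they are independent. Hence $R(\calO)\ll(\log y)^2$. The possible values of $y$ grow geometrically, so one of them has $\log y\gg\sqrt V$ and $R(\calO)\le V$. By (F4), $\#\calT(V)\geq\exp(c\sqrt V)$.

A torus in $\calT(V)$ with shape in $\Omega$ has a basis of periods of norm $O_\Omega(V^{1/3})$. Some bounded integer combination of them avoids the hyperplanes $x_i=x_k$, and the corresponding unit generates the field. By Lemma \ref{le:few} there are only $\exp(O_\Omega(V^{1/3}))$ such tori.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:regulator}]
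By Lemma \ref{le:few}, at most $e^{O(T)}$ primitive fields have $\lambda_1\le T$. Since $\lambda_1\ll R^{1/r}$, the set in question is finite. As in the proof of Theorem \ref{th:volume}(1), it suffices to find $e^{cL}$ primitive fields of the given signature with regulator at most $V$.

Choose $g=q_1\cdots q_{r+1}$, a product of $r_1$ linear and $r_2$ positive definite quadratic monic integer polynomials, such that $g$ has $n-1$ distinct non-zero critical values. This is possible because such products are Zariski dense among monic polynomials. The splitting field of $g(z)-s$ over $\mathbb C(s)$ has group $S_n$ \cite[\S4.4]{Ser2}. It is unramified at $s=0$, hence linearly disjoint from $\mathbb C(s^{1/n})$. By Hilbert's irreducibility theorem, $t^ng(x/t)-1$ has group $S_n$ for almost all integers $t\in[X,2X]$.

For large $t$, a root $\alpha$ then generates a primitive field of the right signature, whose infinite places correspond to the factors $q_j$. The integers $u_j=t^{\deg q_j}q_j(\alpha/t)$ have product $1$, and
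\[ \psi(u_j)=(\log t)\big((\deg q_j)\mathbf 1-n\mathbf 1_j\big)+O(1). \]
Here $\mathbf 1=(1,\dots,1)$, and $\mathbf 1_j$ is the indicator of the embeddings at the $j$-th place. The vectors in brackets span $\fa$, so the regulator is $O((\log X)^r)$.

The conjugates of $u_1$ are unbounded, so for some $k\le n$ the trace of $u_1^k$ is a non-constant polynomial in $t$. By (F1), each field therefore arises from $O((\log X)^r)$ values of $t$. Take $\log X$ to be a small multiple of $L$.
\end{proof}

\section{Periodic tori near a non-resonant shape}
Fix a non-resonant lattice in $\calX$ with basis $b_1,\dots,b_r$. Consider a torus of volume $\ell^r$ whose shape is close to this lattice. Its unit group is $U=\langle-1,u_1,\dots,u_r\rangle$, with $\psi(u_k)/\ell$ close to $b_k$. Put
\[ z_i=(\sigma_iu_1,\dots,\sigma_iu_r)\in\overline\Q^r,\qquad 1\le i\le n. \]
These points are distinct, since $\psi(U)$ spans $\fa$. Let $\fD$ be the content of the non-zero polynomial
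\[ \Delta_U(y)=\prod_{i\neq k}\ \sum_{l=1}^ry^l(\sigma_iu_l-\sigma_ku_l)\in\Z[y]. \]
For any extension $v$ of $v_p$ to $\overline\Q$, Gauss's lemma gives
\begin{equation}\label{eq:content}
v_p(\fD)=\sum_{i\ne k}v(z_i-z_k),
\end{equation}
where the valuation of a vector is the least valuation of a coordinate.

\subsection{Counting tori with a given unit group}
We use a consequence of Yun's upper bound for orbital integrals \cite[Theorem 1.5]{Yun}. Let $E$ be an \'etale $\Q_p$-algebra of degree $n$, and suppose $\Z_p[\theta]$ has index $p^\delta$ in $\calO_E$. Then the number of $\theta$-stable lattices $M\subset E$ with $\calO_EM=\calO_E$ is at most $p^\delta\exp(O_n(\sqrt\delta))$. The last factor bounds the numbers of partitions that appear in Yun's estimate.

\begin{lem}\label{le:modules}
The number of tori with given $(K,\sigma,U)$ is $O_\varepsilon(\fD^{1/2+\varepsilon})$.
\end{lem}
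\begin{proof}
As $\deg\Delta_U\le n^3$, the gcd of the values of $\Delta_U$ on $\Z$ divides $(n^3)!\,\fD$. So for each $p$ there is $y\in\Z$ such that $\theta_p=\sum y^lu_l$ satisfies $v_p(\disc\theta_p)\le v_p((n^3)!\,\fD)$. Let $p^{\delta_p}$ be the index of $\Z_p[\theta_p]$ in $\calO_K\otimes\Z_p$, and put $m=\prod p^{\delta_p}$. Then $m^2D_K\ll\fD$.

After scaling $M$, we may assume that $\calO_KM$ is one of $h(\calO_K)$ fixed ideals. The lattice $M$ is determined by its completions, and $M\otimes\Z_p$ is stable under $\theta_p$. By Yun's bound there are $O_\varepsilon(m^{1+\varepsilon})$ choices for each ideal. Now apply (F4).
\end{proof}

\subsection{Polynomials vanishing along the diagonals}
For $\tau>0$, the set of $m\in\R^r$ such that every coordinate of $\sum m_kb_k$ is at most $\tau/n$ is a simplex of volume $\tau^r/r!$. Translate it by an integer vector into the positive orthant, and let $\mathcal S$ be the set of its integer points. We consider polynomials
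\begin{equation}\label{eq:P}
P=\sum_{m_1,\dots,m_n\in\mathcal S}c_{m_1,\dots,m_n}Z_1^{m_1}\cdots Z_n^{m_n}
\end{equation}
with coefficients in $\overline\Q$, where each $Z_i$ is a vector of $r$ variables.

Fix a primitive $s$-th root of unity $\zeta_s$ for each $s$. Given a tuple $I=(i_0,\dots,i_{s-1})$ of $s\geq2$ distinct indices, we may replace the vectors $Z_i$, $i\in I$, by
\[ Y_k=\sum_{l=0}^{s-1}\zeta_s^{-kl}Z_{i_l},\qquad 0\le k<s. \]
Consider the condition that, for every such $I$, every monomial of $P$ in the new variables satisfies $\sum_{k\geq1}w_k\deg_{Y_k}\geq\kappa_s$. We say that $P$ has \emph{type I} or \emph{type II} if this holds with the following data:
\[ \text{(I)}\quad w_k=\frac ks,\quad\kappa_s=\frac{(s-1)\tau}8;\qquad\qquad\text{(II)}\quad w_k=1,\quad\kappa_s=\frac{3s(s-1)\tau}{4n}. \]
Type II says that $P$ vanishes to order at least $\kappa_s$ along the locus where the $Z_i$, $i\in I$, coincide.

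\begin{lem}\label{le:diagonals}
Let $n$ be large, and then $\tau$ large. There is a non-zero polynomial \eqref{eq:P} of each type whose coefficients are algebraic integers, and whose monomials all have the same value of $m_1+\dots+m_n$.
\end{lem}
\begin{proof}
As $\tau\to\infty$, the number of unknowns is asymptotic to $(\tau^r/r!)^n$. Fix $I$. Put $\nu=(s-1)r$, and let $w$ be the geometric mean of $w_1,\dots,w_{s-1}$. The number of forbidden monomials in $Y_1,\dots,Y_{s-1}$ is asymptotic to $(\kappa_s/w)^\nu/\nu!$.

The coefficient of one such monomial is a polynomial in $Y_0$ and the $Z_i$ with $i\notin I$. The exponents of these $Z_i$ lie in $\mathcal S$. By homogeneity in each of the $r$ coordinates, the exponent of $Y_0$ lies in a fixed translate of the $s$-fold sumset of $\mathcal S$. That sumset has at most $(1+o(1))(s\tau)^r/r!$ points.

There are at most $n^s$ tuples of length $s$. So the number of linear conditions they impose, divided by the number of unknowns, has upper limit at most $\varphi_s^\nu$, where
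\[ \varphi_s=n^{s/\nu}\cdot\frac{\kappa_s\,s^{1/(s-1)}(r!)^{1/r}}{w\,\tau\,(\nu!)^{1/\nu}}. \]
Now let $n\to\infty$. We have $n^{s/\nu}\le n^{2/r}\to1$, $(r!)^{1/r}\sim r/e$ and $(\nu!)^{1/\nu}\geq\nu/e$. Hence, uniformly in $s$,
\[ \varphi_s\le(1+o(1))\frac{\kappa_s\,s^{1/(s-1)}}{(s-1)\,w\,\tau}. \]
For type I we have $w=(s!/s^s)^{1/(s-1)}\geq1/e$ and $s^{1/(s-1)}\le2$, so the fraction is at most $e/4$. For type II it equals $3s^{s/(s-1)}/(4n)$, which increases with $s$ and is at most $3/4+o(1)$. So for large $n$ we have $\varphi_s\le0.8$ for all $s$, and $\sum_s\varphi_s^\nu<1$. A non-zero solution therefore exists for large $\tau$.

The space of solutions is stable under multiplying all the $Z_i$ coordinatewise by one element of $(\overline\Q^\times)^r$. Choose an eigenvector for this action and clear denominators.
\end{proof}

\begin{prop}\label{pr:remak}
Let $n$ be large. Every non-resonant lattice in $\calX$ has an open neighbourhood $\mathcal W$ with the following property. Every torus with shape in $\mathcal W$ and sufficiently large volume $\ell^r$ satisfies
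\[ \log D_K\le9\ell\qquad\text{and}\qquad\log\fD\le1.4\,n\ell. \]
\end{prop}
\begin{proof}
Fix $\tau$ and a polynomial $P$ of either type from Lemma \ref{le:diagonals}. Put $\xi=P(z_1,\dots,z_n)$, an algebraic integer. Constants in this proof may depend on $P$.

\textbf{Non-vanishing:}
Since $\psi(u_k)$ has coordinate sum zero,
\[ \log|z_1^{m_1}\cdots z_n^{m_n}|=\sum_{i,k\le r}(m_i-m_n)_k\,\psi(u_k)_i. \]
Distinct monomials of $P$ have the same sum $\sum m_i$, so they have distinct tuples $(m_i-m_n)_i$. By non-resonance, they give distinct numbers $\sum(m_i-m_n)_k(b_k)_i$. If $\mathcal W$ is small, one monomial therefore exceeds all the others by a factor $e^{c\ell}$ with $c>0$ fixed. So $\xi\ne0$ for large $\ell$.

\textbf{Size:}
A Galois automorphism permutes the $z_i$ and conjugates the coefficients of $P$. The translation in the definition of $\mathcal S$ multiplies each monomial by the norm of a unit, which is $\pm1$. So, for small $\mathcal W$, every conjugate of $\xi$ is $O(e^{1.01\tau\ell})$. Suppose that $v(\xi)\geq e_p\geq0$ for every prime $p$ and every extension $v$ of $v_p$. Taking the norm of $\xi$ then gives
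\begin{equation}\label{eq:product}
\sum_pe_p\log p\le1.01\tau\ell+O(1).
\end{equation}

\textbf{Type I:}
Let $p>n$, and use $v$ to embed $\overline\Q$ in $\overline\Q_p$. Ramification at $p$ is tame. So $K\otimes\Q_p^{\mathrm{ur}}$ is a product of fields $\Q_p^{\mathrm{ur}}(\pi)$ with $\pi^s=p$, and $v_p(D_K)$ is the sum of the numbers $s-1$.

Order the embeddings of one factor as $\pi\mapsto\zeta_s^l\pi$, $0\le l<s$. An integer of this factor is $\sum_{k<s}a_k\pi^k$ with the $a_k$ integral in $\Q_p^{\mathrm{ur}}$. Hence the vector $Y_k$ attached to this tuple has valuation at least $k/s$ at our point. Change variables for all factors at once. The coefficients of $P$ remain $v$-integral, as $p\nmid s$. We obtain $v(\xi)\geq\frac\tau8v_p(D_K)$. By \eqref{eq:product} and (F2), $\log D_K\le8.08\ell+O(1)$.

\textbf{Type II:}
Let $p$ be any prime. For $x>0$, the condition $v(z_i-z_k)\geq x$ is an equivalence relation on the indices. These relations are nested, so we may renumber the indices to make all their classes intervals. Write $P$ in the variables $Z_1$ and $X_i=Z_{i+1}-Z_i$. Its coefficients remain integral.

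Consider a monomial with degree $d_i$ in $X_i$. For each class $I$ we have $\sum_{i,i+1\in I}d_i\geq\kappa_{\#I}$, where $\kappa_1=0$. So the valuation of the monomial at our point is at least
\[ \sum_id_i\,v(z_{i+1}-z_i)=\int_0^\infty\sum_I\sum_{i,i+1\in I}d_i\,dx\geq\frac{3\tau}{4n}\int_0^\infty\sum_I\#I\,(\#I-1)\,dx, \]
where $I$ runs over the classes at level $x$. By \eqref{eq:content} the last integral is $v_p(\fD)$. Now \eqref{eq:product} gives $\log\fD\le1.35\,n\ell+O(1)$.
\end{proof}

\subsection{Singularity of the limit measures}
\begin{proof}[Proof of Theorem \ref{th:volume}(3)]
We count the tori in $\calT(V)$ with shape in $\mathcal W$. Proposition \ref{pr:remak} applies to all but finitely many of them, and $\ell\le L$. By (F3) there are $O(\exp(9c_0(\log n)^2L))$ choices for $(K,\sigma)$. By (F1) the index of $U$ in $\calO_K^\times$ is $O(V)$, so there are $V^{O(1)}$ choices for $U$. By Lemma \ref{le:modules} each triple gives $O(e^{0.71nL})$ tori. With Lemma \ref{le:many} we get
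\[ \mu_V(\mathcal W)\le\exp\Big(\big(0.71n+9c_0(\log n)^2-n+1+o(1)\big)L\Big). \]
For large $n$ this is $O(e^{-nL/4})$. Let $\mathcal Z$ be the complement of the union of all the sets $\mathcal W$. It is closed and consists of resonant lattices. A compact set disjoint from $\mathcal Z$ is covered by finitely many $\mathcal W$.
\end{proof}

\section{Small units along a pencil of polynomials}
From now on the signature is arbitrary. Fix $a,A>0$ and $0<\varepsilon<1/2$. Constants in this section may depend on them. Let $T$ be large, $H=e^{aT}$ and $1\le C\le T^{1/2-\varepsilon}$. Let $f\in\Z[x]$ be monic of degree $n$ and height at most $e^{AT}$, with $f(0)=\pm1$. Put
\[ f_t=f+tx^{n-1},\qquad\Delta(t)=\disc f_t. \]
Call an integer $j$ \emph{bad} if the following hold, where $\alpha_j$ is a root of $f_j$ and $K_j=\Q(\alpha_j)$:
\begin{itemize}
\item $f_j$ has Galois group $S_n$, and $|D_{K_j}|\geq H$;
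\item some $\beta_j\in\calO_{K_j}^\times$ satisfies $|\psi(\beta_j)|_\infty\le CT$ and $\psi(\beta_j)\notin\R\psi(\alpha_j)$.
\end{itemize}

\begin{prop}\label{pr:pencil}
There are a constant $c>0$ and an integer $N=N(T,C)$, with $\exp(cT/C^2)\le N\le H$, such that the following holds. If $\Delta$ has no complex zero in $|t|\le2H$, then at most $N^{1-c}$ integers in $[0,N]$ are bad.
\end{prop}

\subsection{Two lemmas}
The first lemma produces the auxiliary polynomial. Vectors carry the sup norm, and matrices the corresponding operator norm.

\begin{lem}\label{le:siegel}
Let $Q\geq H\geq4$. Let $\mathsf M(t)$ be an $m\times m$ matrix, holomorphic near the disc $|t|\le H$, with real Taylor coefficients at $0$. Suppose that $\mathsf M$ and $\mathsf M^{-1}$ have norm at most $Q$ on the disc. For an integer $E\geq1$ put
\[ B=|\det\mathsf M(0)|^{1/m}\exp\Big(\frac{10(\log Q)^2}{E\log H}\Big). \]
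Then there is a non-zero $q\in\Z[t]^m$, of degree less than $E$ and height at most $2QB$, such that $|\mathsf M(t)q(t)|\le3EN^EB$ whenever $1\le N\le\sqrt H/2$ and $|t|\le N$.
\end{lem}
\begin{proof}
Put $\delta=|\det\mathsf M(0)|^{1/m}$. For $q\in\R[t]^m$ of degree less than $E$, write $\mathsf Mq=\sum y_lt^l$. The map $q\mapsto(y_0,\dots,y_{E-1})$ is block triangular, with determinant $\pm\delta^{mE}$. So the body $\mathcal K=\{q:|y_l|\le\delta\text{ for }l<E\}$ has volume $2^{mE}$.

The $k$-th Taylor coefficients of $\mathsf M^{\pm1}$ have norm at most $QH^{-k}$. Hence on $\mathcal K$ the coefficients of $q$ are at most $2Q\delta$, and
\[ |y_{E+k}|\le4Q^2\delta H^{-k-1}\le Q^2\delta H^{-k}\qquad(k\geq0). \]
Let $E_0=\lceil4\log Q/\log H\rceil\le5\log Q/\log H$. Define $\mathcal K'\subset\mathcal K$ by the $mE_0$ further conditions $|y_{E+k}|\le\delta H^{-k}$, $k<E_0$. On $\mathcal K'$ we have $|y_{E+k}|\le\delta H^{-k/2}$ for all $k\geq0$.

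If a linear form $\phi$ satisfies $|\phi|\le1$ on a symmetric convex body and $\eta\le1$, then the slab $|\phi|\le\eta$ contains at least a fraction $\eta$ of the volume. Indeed, by Brunn's theorem, the volume of the section $\phi=x$ is a non-increasing function of $|x|$. So $\mathcal K'$ has volume at least $2^{mE}Q^{-2mE_0}$. By Minkowski's theorem, $Q^{2E_0/E}\mathcal K'$ contains a non-zero integer point. Since $Q^{2E_0/E}\delta\le B$, summing the series gives the claim.
\end{proof}

The second lemma uses a theorem of Paredes--Sasyk \cite[Theorem 1.2]{PS}. Let $G\in\Z[t,Y]$ be irreducible, of degrees $d_t,d_Y\geq1$ and height $H_G$. Then the number of integers $|j|\le N$ for which $G(j,Y)$ has an integer root is
\begin{equation}\label{eq:PS}
\ll d_Y^{12}\,d_t^5\,(1+\log H_G)^6N^{1/d_Y}.
\end{equation}

\begin{lem}\label{le:points}
Let $G\in\Z[t,Y]$ be non-zero, of bounded degree in $Y$, of degree at most $T^2$ in $t$, and of height at most $e^{T^2}$. Let $T$ be large and $\log N\geq T^\varepsilon$. For all but $N^{1-\varepsilon/50}$ integers $j\in[0,N]$, every integer root of $G(j,Y)$ equals $z(j)$ for some $z\in\Q[t]$ with $G(t,z(t))=0$.
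\end{lem}
\begin{proof}
The irreducible factors of $G$ have height $e^{O(T^2)}$, by Gelfond's inequality. Those not involving $Y$ vanish for at most $T^2$ values of $j$. Those of degree at least $2$ in $Y$ account for $T^{O(1)}N^{1/2}$ values, by \eqref{eq:PS}. It remains to treat a factor $g_1(t)Y-g_0(t)$ with $g_1$ non-constant. If it has an integer root at $t=j$, then $g_1(j)$ divides the resultant $R\ne0$ of $g_0$ and $g_1$. Since $\log|R|=O(T^4)$, at most $T^5$ primes divide $R$.

Let $g$ be the primitive part of $g_1$, of degree $d\le T^2$. Discard the $O(d\sqrt N)$ integers within distance $\sqrt N$ of a complex root of $g$. The others satisfy $|g(j)|\geq N^{d/2}$.

For $p\mid R$, let $\theta_{p,1},\dots,\theta_{p,d}$ be the roots of $g$ in $\overline\Q_p$. By Gauss's lemma,
\[ v_p(g(j))=\sum_k\max\big(0,v_p(j-\theta_{p,k})\big). \]
Choose an integer $j_{p,k}\in[0,N]$ that is $p$-adically closest to $\theta_{p,k}$. Then $v_p(j-j_{p,k})\geq v_p(j-\theta_{p,k})$ for all $j\in[0,N]$. Choose $j_k\in\Z$ congruent to $j_{p,k}$ modulo $p^{v_p(R)}$ for every $p\mid R$. If $g(j)\mid R$, it follows that $|g(j)|\le\prod_k\gcd(j-j_k,R)$. So $\gcd(j-j_k,R)\geq N^{1/2}$ for some $k$.

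This gcd has a prime factor larger than $N^{1/4}$, or a divisor $m\in[N^{1/4},N^{1/2}]$. For fixed $k$, the first case allows $O(T^5N^{3/4})$ values of $j$. In the second case we use Rankin's trick with $\eta=\varepsilon/10$. The number of values of $j$ is
\[ \ll\sum_{m\mid R,\ m\geq N^{1/4}}\frac Nm\le N^{1-\eta/4}\prod_{p\mid R}(1-p^{\eta-1})^{-1}\le N^{1-\eta/4}\exp\big(O(T^{5\eta})\big). \]
Since $T^{5\eta}=o(\log N)$, the lemma follows.
\end{proof}

\subsection{Small units come from the generic fibre}
\begin{proof}[Proof of Proposition \ref{pr:pencil}]
The roots $x_1(t),\dots,x_n(t)$ of $f_t$ are holomorphic near $|t|\le H$, and are bounded there by $e^{O(T)}$. On this disc $|\Delta(t)|\geq2^{-\deg\Delta}|\Delta(0)|\gg1$. Fix $A_1$, depending only on $n$ and $A$, such that $|\Delta(0)|\le e^{A_1T}$. Fix integers
\begin{equation}\label{eq:s}
s>2+n^3(A_1+3)/a,\qquad d=s^2.
\end{equation}
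Put $E=\lceil A_2C^2\rceil$ and $N=\lfloor e^{T/E}\rfloor$, where $A_2$ is a large constant. Then $N\le\sqrt H/2$ and $\log N\gg T/C^2$. In particular $\log N\geq T^\varepsilon$.

For bad $j\in[0,N]$, number the embeddings of $K_j$ by $\sigma_i\alpha_j=x_i(j)$. Divide these $j$ into $O(T^{2n})$ classes according to the integer parts of the coordinates of $\psi(\beta_j)$. It suffices to show that each class $J$ has at most $N^{1-\varepsilon/60}$ elements. Suppose not. Let $w=\psi(\beta_{j_0})$ for one $j_0\in J$, so that $|\psi(\beta_j)-w|_\infty\le1$ on $J$.

\textbf{The auxiliary polynomial:}
We look for
\[ P(t,x,y,X)=\sum_{h<d}q_h\,(x-y)^{\max(s-h,0)}(X-1)^h=\sum_{h<d}p_hX^h. \]
Here each $q_h$ is a combination of the monomials $x^uy^v$, with $0\le u<n$ and $0\le v<n-1$. The coefficients of these combinations form a vector $q\in\Z[t]^m$, with $m=dn(n-1)$. Let $\mathsf M(t)$ be the matrix that sends $q$ to the $m$ values
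\[ e^{h(w_i-w_k)}\,p_h\big(t,x_i(t),x_k(t)\big),\qquad h<d,\quad i\ne k. \]
It is a product of four matrices.
\begin{itemize}
\item The first evaluates the $q_h$. It has $d$ blocks $(x_i^ux_k^v)$. Each block is a product of block Vandermonde matrices, and its determinant has absolute value $|\Delta|^{(n-1)/2}|\Delta|^{(n-2)/2}$.
\item The second multiplies by the powers of $x_i-x_k$. It contributes $|\Delta|^{s(s+1)/2}$.
\item The third expands the powers of $X-1$, and is unipotent.
\item The fourth multiplies by the weights $e^{h(w_i-w_k)}$, whose product is $1$.
\end{itemize}
Since $d=s^2$, we get $|\det\mathsf M(0)|^{1/m}\le|\Delta(0)|\le e^{A_1T}$. \emph{This bound does not depend on $s$ or $C$.} Also $|\det\mathsf M(t)|\gg1$ on the disc. By Cramer's rule, $\mathsf M^{\pm1}$ have norm $e^{O(CT)}$ there.

For real $t$, the rows of $\mathsf M$ are real or come in conjugate pairs, because $w$ has equal coordinates at conjugate embeddings. Replace each pair by its real and imaginary parts. This does not increase the absolute value of the determinant, and changes norms by a factor at most $2$.

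Apply Lemma \ref{le:siegel} with $Q=e^{O(CT)}$. If $A_2$ is large enough, then $B\le e^{(A_1+1)T}$. We obtain $q\ne0$, of degree less than $E$ and height $e^{O(CT)}$. Since $N^E\le e^T$, for $j\in J$ and $i\ne k$ we have
\begin{equation}\label{eq:small}
\big|P\big(j,x_i(j),x_k(j),\sigma_i\beta_j/\sigma_k\beta_j\big)\big|\le6de^{2d}EN^EB\le e^{(A_1+3)T}.
\end{equation}

\textbf{Vanishing:}
Fix $j\in J$. As the Galois group is $S_n$, the numbers in \eqref{eq:small} are the conjugates of one integer $\xi$ of the field $\Q(x_1(j),x_2(j))$.

Let $p\mid D_{K_j}$. Some inertia element above $p$ moves a root of $f_j$. After conjugation we may assume that it sends $x_1(j)$ to $x_2(j)$. Then $x_1(j)-x_2(j)$ and $\sigma_1\beta_j/\sigma_2\beta_j-1$ lie in a common prime $\mathfrak p$ of this field above $p$. Since $P\in(x-y,X-1)^s$, we get $\xi\in\mathfrak p^s$, and so $p^s\mid\Nm\xi$.

By (F2), the product of the ramified primes is at least $e^{aT/n}$. But $|\Nm\xi|\le e^{n^2(A_1+3)T}$ by \eqref{eq:small}. The choice \eqref{eq:s} forces $\xi=0$.

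\textbf{The units are algebraic in $t$:}
Put
\[ G(t,X)=f_t(X)\prod_{i\ne k}P\big(t,x_i(t),x_k(t),X\big). \]
By the theorem on symmetric polynomials, $G\in\Z[t,X]$. It has bounded degree in $X$, degree $O(C^2)$ in $t$, and height $e^{O(CT)}$. It is not zero: some $j\in J$ has $q(j)\ne0$, and the numbers $x_i(j)^ux_k(j)^v$ are linearly independent over $\Q$ for each pair $i\neq k$. For every $j\in J$, all the $\sigma_i\alpha_j$ and all the $\sigma_i\beta_j/\sigma_k\beta_j$ with $i\ne k$ are roots of $G(j,X)$.

Let $\gamma_j=\beta_j^n/\Nm\beta_j$. This is a unit of norm $1$, and $\sigma_i\gamma_j=\prod_{k\ne i}\sigma_i\beta_j/\sigma_k\beta_j$. So, for $1\le u\le n$ and $0\le v<n$, the rational integer $\Tr(\gamma_j^u\alpha_j^v)$ is the value of a fixed integer polynomial $\Phi_{u,v}$ at a tuple of roots of $G(j,X)$.

Form the product of $Y-\Phi_{u,v}$ over all tuples of roots of $G(t,X)$, and multiply it by a bounded power of the leading coefficient of $G$. The result is a non-zero $G_{u,v}\in\Z[t,Y]$, whose coefficients are universal polynomials in those of $G$. It satisfies the hypotheses of Lemma \ref{le:points}. It vanishes at $(j,\Tr(\gamma_j^u\alpha_j^v))$ for all $j\in J$, except perhaps at the $O(C^2)$ zeros of that leading coefficient.

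Each $G_{u,v}$ has boundedly many roots in $\Q[t]$, all of degree at most $T^2$. By Lemma \ref{le:points} and the pigeonhole principle, there are $J'\subset J$ with $\#J'>T^3$, and $z_{u,v}\in\Q[t]$ of degree at most $T^2$, such that
\[ \Tr(\gamma_j^u\alpha_j^v)=z_{u,v}(j)\qquad\text{for all }j\in J'\text{ and all }u,v. \]

\textbf{Conclusion:}
The ring $\mathcal A=\Q[t,x]/(f_t)$ is $\Q[x,x^{-1}]$, because $f_t(0)=\pm1$ and $t=-f(x)/x^{n-1}$. Define $\gamma\in\Delta^{-1}\mathcal A$ by $\Tr(\gamma x^v)=z_{1,v}$ for $0\le v<n$, with traces taken over $\Q(t)$. It specialises to $\gamma_j$ at each $j\in J'$.

The rational functions $\Tr(\gamma^u)-z_{u,0}$ and $\Nm\gamma-1$ have degree $O(T^2)$ and vanish on $J'$, so they are zero. Thus $\gamma$ is integral over $\Q[t]$ and has norm $1$. As $\mathcal A$ is integrally closed, $\gamma$ is a unit of $\mathcal A$, say $\gamma=bx^k$ with $b\in\Q^\times$. Specialising at $j\in J'$ gives $b=\pm1$ and $n\psi(\beta_j)=k\psi(\alpha_j)$. This contradicts the choice of $\beta_j$.
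\end{proof}

\section{Escape of mass in the systole ordering}
For $v\in\fa$, let $s_k(v)$ be the sum of the $k$ largest coordinates of $v$. There is $b>0$ with $s_k(v)\geq2b\|v\|$ for $0<k<n$. Put
\[ \rho=\max\{s_1(v)+\dots+s_{n-1}(v):v\in\fa,\ \|v\|=1\}>0. \]
A \emph{unit polynomial} is an integer polynomial $x^n+a_1x^{n-1}+\dots+a_{n-1}x\pm1$.

For either sign, the generic unit polynomial has group $S_n$, since the variety $x_1\cdots x_n=\pm1$ is irreducible. Cohen's large sieve form of Hilbert's irreducibility theorem \cite[\S13]{Ser1} then gives the following. In any cube of side $X$ in the space of $(a_1,\dots,a_{n-1})$, wherever it is placed, the proportion of integer points with group other than $S_n$ is $O(X^{-1/2}\log X)$. The same bound follows for every box whose sides are all at least $X$.

\begin{lem}\label{le:count}
For large $T$ we have $\#\calF(T)\gg T^{-r}e^{\rho T}$.
\end{lem}
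\begin{proof}
Let $v$ attain the maximum $\rho$. Fix distinct numbers $\zeta_1,\dots,\zeta_n$ of product $1$, real or in conjugate pairs according to the signature. Let $f^*$ be the monic real polynomial with roots $z_i=\zeta_ie^{Tv_i}$, and let $a_k^*$ be its coefficients. For large $T$ we have $|z_i-z_l|\gg\max(|z_i|,|z_l|)$ whenever $i\ne l$. So, for a small fixed $\eta$, the discs $|z-z_i|\le\eta|z_i|$ are disjoint, and on their boundaries
\[ |f^*(z)|\gg\prod_l\max(|z_i|,|z_l|)\gg e^{Ts_k(v)}|z|^{n-k}\qquad(0<k<n). \]
Consider the unit polynomials with the same constant term as $f^*$ and with $|a_k-a_k^*|\le\eta'e^{Ts_k(v)}$, where $\eta'$ is small. By Rouch\'e's theorem, each has exactly one root in each disc. There are $\gg e^{\rho T}$ of them, and almost all have group $S_n$. Those define fields of the right signature, generated by a unit $\alpha$ with $\|\psi(\alpha)\|\le T+O(1)$. By (F1), each field occurs $O(T^r)$ times. Finally, replace $T$ by $T-O(1)$.
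\end{proof}

\begin{proof}[Proof of Theorem \ref{th:systole}]
For each $K\in\calF(T)$ with $\lambda_2(K)\le CT$, choose a generating unit $\alpha$ with $\|\psi(\alpha)\|\le T$. We bound the number of minimal polynomials obtained.

Cover the ball of radius $T$ in $\fa$ by $O(T^r)$ unit balls with centres $v$ satisfying $\|v\|\le T$. Each of our polynomials lies in one of the boxes
\[ |a_k|\le A_0e^{s_k(v)}\qquad(0<k<n), \]
where $A_0\geq1$ is a constant. Each box contains $O(e^{\rho\|v\|})$ unit polynomials. The boxes with $\|v\|\le T/2$ contribute $O(T^re^{\rho T/2})$ in all. By (F3) we can fix $0<a<b/2$ such that only $O(e^{\rho T/2})$ fields have $|D_K|<H=e^{aT}$. We discard these fields too.

A box with $\|v\|>T/2$ has all sides at least $e^{bT}$. So a proportion $O(e^{-bT/3})$ of its polynomials have group other than $S_n$. For each remaining field, the condition $\lambda_2(K)\le CT$ gives a unit $\beta$ with $\psi(\beta)\notin\R\psi(\alpha)$ and $|\psi(\beta)|_\infty\ll CT$. We will apply Proposition \ref{pr:pencil} with $C$ multiplied by a constant and with $\varepsilon/2$ in place of $\varepsilon$.

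Cut the box into lines on which only $a_1$ varies. On a line that contains an irreducible polynomial, the discriminant is a non-zero polynomial in $a_1$ of bounded degree. Cover the line by disjoint blocks of $N+1$ consecutive integers. The blocks whose first point is within $2H$ of a complex zero of the discriminant contain $O(H)$ points in all. This is a proportion $O(e^{-bT/2})$ of the line. In every other block, Proposition \ref{pr:pencil} leaves at most $N^{1-c}$ of our polynomials.

Summing over the boxes, we find $c'>0$ with
\[ \#\{K\in\calF(T):\lambda_2(K)\le CT\}\ll T^re^{\rho T}\exp(-c'T/C^2). \]
Since $T/C^2\geq T^{2\varepsilon}$, Lemma \ref{le:count} gives the stated inequality.

Finally, $\lambda_1(K)\le T$ for all $K\in\calF(T)$, apart from finitely many cyclotomic fields. So, for each fixed $C$, almost all $K\in\calF(T)$ satisfy $\lambda_2/\lambda_1>C$. This ratio is bounded on compact subsets of $\calX$, which proves the last assertion.
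\end{proof}

\end{document}
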